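\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{defi}{Definition}
\newtheorem*{assumpt}{Assumptions on $\mu$}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\trel}{t_{\mathrm{rel}}}

\title{Anomalous growth of the Poincar\'e constant\\ for critical planar Potts models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Glauber dynamics of the critical three-state and four-state Potts models on an $n\times n$ torus or box has relaxation time at least $cn^{2+\delta}$ for some $\delta>0$. Their dynamical critical exponents are thus strictly larger than $2$. The result follows from a general inequality between the correlation length and the Poincar\'e constant of a planar Markov field, which requires no monotonicity, symmetry or translation invariance. The proof combines an approximate Euler--Lagrange equation with a Liouville theorem.
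\end{abstract}

\section{Introduction}

The $q$-state Potts model on a finite graph is the probability measure $\pi$ on colourings $\sigma$ of the vertices with $q$ colours which is proportional to $\exp(\beta\sum_{x\sim y}\mathbf 1_{\sigma_x=\sigma_y})$. We write $\trel$ for the best constant in the Poincar\'e inequality
$$\Var_\pi(f)\leq \trel\sum_x \E_\pi\Var_\pi\big(f\,\big|\,\sigma_y,\ y\neq x\big).$$
It is the inverse spectral gap of the Glauber dynamics, in which each spin is resampled at rate one. On $\Z^2$, for $q\le 4$, the model has a continuous phase transition at $\beta_c=\log(1+\sqrt q)$ \cite{DST}. At this point one expects $\trel\approx n^{z}$ in a system of side $n$, where $z$ is called the dynamical critical exponent \cite{HH}. The Gaussian free field has the diffusive value $z=2$. For the Potts models the slowing down is predicted to be anomalous: simulations give $z\approx2.19$ for $q=3$ and $z\approx2.30$ for $q=4$ (see \cite[Table I]{MSW1}).

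The classical lower bound on $\trel$ comes from taking the magnetization as a test function \cite{Hal}. It is of the order of the susceptibility, hence at most of order $n^2$. Lubetzky and Sly \cite{LS} proved a polynomial upper bound for the Ising model. Gheissari and Lubetzky \cite{GL} then obtained a polynomial upper bound for $q=3$ and a quasi-polynomial one for $q=4$.

The best lower bound known to us is due to Masaoka, Soejima and Watanabe \cite{MSW1,MSW2}. They observed that an inequality of Gosset and Huang \cite{GH} for frustration-free Hamiltonians bounds the correlation length $\xi$ of any local reversible dynamics:
\begin{equation}\label{known}
\xi\leq C\,\trel^{1/2},\qquad\text{whence}\qquad \trel\geq c\,n^2/\log^2 n\quad\text{at criticality.}
\end{equation}
In this generality the exponent $\frac12$ is optimal. We improve it for a class of planar fields, and deduce the strict inequality $z>2$.

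Let us describe the framework. The torus $\R^2/n\Z^2$ is endowed with the supremum distance. We denote closed balls by $B(x,r)$ and set $A^{+r}:=A+B(0,r)$. Finitely many points of the torus carry a spin with values in a finite set. A \emph{Markov field} is a probability measure $\mu$ on spin configurations which is a product of nonnegative factors, each depending on the spins in a set of diameter at most $1$. Let $\Omega$ be its support. Let $P_A$ be the conditional expectation given the spins outside $A$, acting on $L^2(\mu)$, and let $Q_A:=1-P_A$. We call $C_P(\mu)$ the best constant in
$$\Var_\mu(f)\leq C_P(\mu)\sum_{x\in\Z^2/n\Z^2}\|Q_{B(x,1)}f\|^2 .$$

\begin{assumpt}
There is an integer $m\ge 10$ with the following property. For all $s\in[m,n/m]$ and all sets $A$ of diameter at most $n/m$, there are independent random maps $\Phi_1,\dots,\Phi_J:\Omega\to\Omega$ and sets $D_1,\dots,D_J\subset A^{+s}$ of diameter at most $s$ such that:
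\begin{enumerate}
\item\label{loc} $\Phi_j$ reads and modifies only the spins in $D_j$.
\item\label{dens} If $\sigma$ has law $\mu$ and is independent of $\Phi_j$, the law of $\Phi_j(\sigma)$ is at most $m\mu$.
\item\label{depth} The sequence $(D_j)$ splits into at most $m$ consecutive layers, each made of pairwise disjoint sets. A ball of radius $s$ meets $D_j$ for at most $m$ indices $j$.
\item\label{erase} The restriction of $\Phi_J\circ\dots\circ\Phi_1(\sigma)$ to $A$ does not depend on $\sigma$.
\end{enumerate}
\end{assumpt}

These assumptions say that, at every scale, the configuration can be erased by a bounded number of rounds of block updates, each of which distorts $\mu$ by a bounded factor. This is a scale-invariant mixing property, compatible with power-law correlations. Our general result is the following.

\begin{thm}\label{main}
Under Assumptions \ref{loc}--\ref{erase}, there are $\delta,c,C>0$ depending only on $m$ such that, if $f$ and $g$ depend on the spins in two sets at distance $d$ from each other,
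$$|\Cov_\mu(f,g)|\leq C\exp\left(-\frac{c\,d}{(1+C_P(\mu))^{1/(2+\delta)}}\right)\sqrt{\Var_\mu(f)\Var_\mu(g)}.$$
\end{thm}

In Section \ref{secpotts} we check the assumptions for the Edwards--Sokal extension of the Potts model, and obtain the announced bound.

\begin{thm}\label{potts}
Let $q\in\{3,4\}$. There are $\delta,c>0$ such that at $\beta=\beta_c$, on the torus $(\Z/n\Z)^2$ and on the $n\times n$ box with free boundary condition,
$$\trel\geq c\,n^{2+\delta}.$$
Moreover, for $0<\beta<\beta_c$, the relaxation time on the torus satisfies $\liminf_n\trel\geq c\,\xi(\beta)^{2+\delta}$, where $\xi(\beta)$ is the infinite-volume correlation length along an axis.
\end{thm}

The proof applies without change to $q=2$. We compare block dynamics at scales $r$ and $Kr$, and show that for large $K$ their Poincar\'e constants differ by a factor at least $2K^2$ (Section \ref{secgrowth}). Otherwise the diffusive bound would be attained up to a constant. An optimizer would then satisfy an approximate Euler--Lagrange equation, and its gradient would converge to a stationary divergence-free field. The formulas of Section \ref{secloc} make this precise, and a Liouville theorem (Section \ref{secliou}) gives a contradiction.

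Several ideas are borrowed. The computation in Lemma \ref{knabe} is the one behind the finite-size criteria of Knabe \cite{Kn} and Gosset--Mozgunov \cite{GM}. Corollary \ref{diffusive} is a version of the coarse-graining estimate of Anshu, Arad and Vidick \cite{AAV}. The passage to a stationary field and the use of correctors are in the spirit of Varadhan's non-gradient method \cite{Var}. Strict subdiffusivity and its link with singular gradients have analogues on fractals \cite{Kaj,KM}.

Throughout, $c$ and $C$ denote positive constants which depend only on $m$ unless otherwise stated.

\section{The block process}\label{secblock}

The Markov property gives
\begin{equation}\label{markov}
P_{A'}\leq P_A\ \text{ if }A\subset A',\qquad P_AP_{A'}=P_{A\cup A'}\ \text{ if }\dist(A,A')>1 .
\end{equation}
In the second case $P_A$ and $P_{A'}$ commute, and $Q_{A\cup A'}\le Q_A+Q_{A'}$.

\subsection{Two Poincar\'e inequalities}

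The assumptions are used only through the next proposition. Its second part says that sums of local functions satisfy a Poincar\'e inequality with an exponent smaller than $2$. We choose any origin on the torus, and identify a neighbourhood of it with a subset of $\R^2$.

\begin{prop}\label{twopoinc}
Set $\kappa:=m+2$. There is $\alpha=\alpha(m)\in(0,1]$ such that the following holds when $s\geq m$, $M\geq\kappa$ and $n\geq CMs$.
\begin{enumerate}
\item[(a)] If $A$ has diameter at most $Ms$, then for all $f$,
$$\|Q_Af\|^2\leq C(m,M)\sum_{x\in s\Z^2\cap A^{+\kappa s}}\|Q_{B(x,s)}f\|^2 .$$
\item[(b)] Let $\Lambda=B(0,5Ms)$, and let $f=\sum_i f_i$ be a finite sum with $P_{\Lambda\setminus B(z_i,2s)}f_i=f_i$ for some points $z_i$. Then
$$\|Q_{B(0,Ms)}f\|^2\leq CM^{2-\alpha}\sum_{x\in s\Z^2\cap\Lambda}\|Q_{B(x,s)}f\|^2 .$$
\end{enumerate}
\end{prop}

\begin{proof}
Apply the assumptions to $A^{+ms}$ and set $T_jf(\sigma):=\E f(\Phi_j(\sigma))$. Then $\|T_j\|\leq\sqrt m$ on $L^2(\mu)$, and $1-T_j=(1-T_j)Q_{D_j}$. Take two configurations which agree outside $A$. Their disagreement set spreads by at most $s$ in each layer, so it stays in $A^{+ms}$, where the outputs coincide. Hence $T_1\cdots T_Jf$ does not depend on the spins in $A$, and
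\begin{equation}\label{telescope}
Q_Af=Q_A\sum_j g_j,\qquad g_j:=T_1\cdots T_{j-1}(1-T_j)f .
\end{equation}
Each $D_j$ lies in a ball $B(x_j,s)$ with $x_j\in s\Z^2\cap A^{+\kappa s}$, and each point occurs at most $m$ times among the $x_j$. In particular $J\leq CM^2$, and (a) follows.

For (b), take $A=B(0,Ms)$ and fix the spins outside $\Lambda$. By the hypothesis on $f$, the function $(1-T_j)f$ depends only on the spins in $D_j^{+4s}$. Each layer enlarges this set by at most $s$. So $g_j$ depends only on the spins in $B(x_j,Cs)$, and at most $C$ of the operators in its definition act nontrivially. This gives
\begin{equation}\label{gj}
\|g_j\|\leq C\|Q_{B(x_j,s)}f\| .
\end{equation}

Let us bound correlations. Apply the assumptions to a ball $B(x,R)$ at scale $R$. There are at most $4m$ maps, so they send $\mu$ to a law bounded by $C\mu$. Under this law the spins outside $B(x,2R)$ are distributed as under $\mu$, and are independent of those in $B(x,R)$. Hence the conditional laws under $\mu$ of the spins in $B(x,R)$, given those outside $B(x,2R)$, all dominate one measure of mass $c$. Thus $P_{B(x,2R)}$ maps functions of the spins in $B(x,R)$ to functions of the spins in $B(x,3R)$, and contracts their oscillation by a factor $1-c$. By iteration, $P_{B(x,R')}$ contracts it by $C(R/R')^{2\alpha}$ for some $\alpha\in(0,1]$.

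Suppose $B(x,R')\subset\Lambda$, and keep the spins outside $\Lambda$ fixed. Composing $P_{B(x,R')}$ with the conditional expectation given the spins in $B(x,R)$, we get a self-adjoint Markov operator on functions of these spins. By the contraction property, its nontrivial eigenvalues are at most $C(R/R')^{2\alpha}$. So the conditional correlation between a function of the spins in $B(x,R)$ and a function of those outside $B(x,R')$ is at most $C(R/R')^\alpha$. Therefore
$$|\langle Q_\Lambda g_i,Q_\Lambda g_j\rangle|\leq C\big(1+|x_i-x_j|/s\big)^{-\alpha}\|g_i\|\,\|g_j\| .$$
The row sums of the kernel $(1+|x_i-x_j|/s)^{-\alpha}$ are at most $CM^{2-\alpha}$. Since $Q_A\leq Q_\Lambda$, we conclude with \eqref{telescope} and \eqref{gj}.
\end{proof}

\subsection{Local systems}

Gradients of slow functions may concentrate on rare events. For this reason we take limits of Hilbert spaces rather than of measures.

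\begin{defi}
A local system is a real Hilbert space $\cH$ with orthogonal projections $P_A=1-Q_A$, indexed by the bounded sets $A\subset\R^2$, and an orthogonal representation $\tau$ of $\Z^2$. We require that $\tau_xP_A\tau_x^{-1}=P_{A+x}$, that \eqref{markov} holds, and that Proposition \ref{twopoinc}(a),(b) hold for all integers $s\geq1$ and all $M\geq\kappa$, with the same constants. We write $Q_x:=Q_{B(x,1)}$ for $x\in\Z^2$.
\end{defi}

Finite direct sums of local systems are local systems. So is the rescaling $(P_{sA},\tau_{sx})$ by an integer $s\geq1$. Fix a free ultrafilter. The ultraproduct of a sequence of Hilbert spaces is the Hilbert space of bounded sequences, modulo those tending to $0$ along the ultrafilter, with the limiting scalar product. Each instance of the above properties involves finitely many operators and vectors. Hence an ultraproduct is a local system as soon as each instance holds for all large indices. For (b), one represents $f_i$ by a sequence in the range of $P_{\Lambda\setminus B(z_i,2s)}$.

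\section{Localization formulas}\label{secloc}

In this section we work in a local system. Let $\Lambda\subset\Z^2$ be finite and let $H:=\sum_{x\in\Lambda}Q_x$. Only \eqref{markov} is used, so the first two statements also hold for blocks indexed by a discrete torus (of side a multiple of $k$ in Corollary \ref{diffusive}).

\begin{lemm}\label{knabe}
Let $(\chi_u)$ be a finite family of functions on $\Lambda$. Suppose that $\sum_u\chi_u(x)^2=a$ for all $x$, and that $\sum_u(\chi_u(x)-\chi_u(y))^2\leq b$ when $|x-y|\leq3$. Then for all $f$,
$$\sum_u\Big\|\sum_x\chi_u(x)Q_xf\Big\|^2\leq a\|Hf\|^2+24\,b\,\langle f,Hf\rangle .$$
\end{lemm}

\begin{proof}
The left-hand side equals
$$a\|Hf\|^2-\frac12\sum_{x,y}\sum_u(\chi_u(x)-\chi_u(y))^2\langle Q_xf,Q_yf\rangle .$$
If $|x-y|>3$, the two projections commute and $\langle Q_xf,Q_yf\rangle=\|Q_xQ_yf\|^2\geq0$. For each $x$, the $48$ remaining terms are bounded by the Cauchy--Schwarz inequality.
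\end{proof}

The first consequence is the diffusive bound.

\begin{corol}\label{diffusive}
For all integers $k\geq4$, we have $\min(1,k^2H)\leq C\sum_{x\in k\Z^2\cap\Lambda^{+k}}Q_{B(x,k)}$.
\end{corol}

\begin{proof}
Given $F$, let $f:=\min(H^{-1},k^2)F$ and $X:=Hf=\min(1,k^2H)F$. Both $\|X\|^2$ and $k^{-2}\langle f,Hf\rangle$ are at most $\langle F,X\rangle$. Set $\chi(x):=(1-4|x|/k)_+$ and $X_u:=\sum_{x\in\Lambda}\chi(x-u)Q_xf$ for $u\in\Z^2$. Lemma \ref{knabe} gives $\sum_u\|X_u\|^2\leq Ck^2\langle F,X\rangle$. Moreover $\sum_uX_u=(\sum\chi)X$, and $X_u$ lies in the range of $Q_{B(x,k)}$, where $x\in k\Z^2$ is a point nearest to $u$. Thus
$$ck^2\langle F,X\rangle\leq\Big(Ck^2\sum_{x\in k\Z^2\cap\Lambda^{+k}}\|Q_{B(x,k)}F\|^2\Big)^{1/2}\big(Ck^2\langle F,X\rangle\big)^{1/2}.\qedhere$$
\end{proof}

For an integer $s\ge4$ and a shift $z\in\{0,\dots,s-1\}^2$, we call \emph{cells} the squares $z+sy+[1,s-1]^2$, $y\in\Z^2$. They are at distance at least $2$ from each other. We write $\E_z$ for the average over $z$.

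\begin{corol}\label{cells}
Let $X=\sum_{x\in\Lambda}U_x$ with $Q_xU_x=U_x$. For each $z$, let $\Pi_z=P_D$, where $D$ is a finite union of cells which includes all those meeting $\Lambda$. Then for $4\leq w\leq s$,
$$\E_z\|\Pi_zX\|^2\leq C\,\frac ws\Big(\|X\|^2+w^{-2}\sum_x\|U_x\|^2\Big).$$
\end{corol}

\begin{proof}
Let $f:=(H+\varepsilon)^{-1}X$. Since $X\perp\ker H$, we have $Hf\to X$ as $\varepsilon\to0$. From $\langle f,Hf\rangle\leq\langle f,X\rangle=\sum\langle Q_xf,U_x\rangle$ we get $\langle f,Hf\rangle\leq\sum\|U_x\|^2$. Let $d_z(x)$ be the distance from $x$ to the horizontal and vertical lines through $z+s\Z^2$, and let $\chi_z:=\min(1,(2-d_z/w)_+)$. If $x\in\Lambda$ and $\chi_z(x)\neq1$, then $B(x,1)\subset D$ and $\Pi_zQ_x=0$. Hence $\Pi_zHf=\Pi_z\sum\chi_z(x)Q_xf$. Apply Lemma \ref{knabe} to the family $(\chi_z/s)$, for which $a\leq Cw/s$ and $b\leq C/(ws)$, and let $\varepsilon\to0$.
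\end{proof}

\section{A Liouville theorem}\label{secliou}

Let $V$ be a vector in a local system. Set $V_x:=\tau_xV$ and $V(\chi):=\sum_{x\in\Z^2}\chi(x)V_x$ for compactly supported $\chi$. We say that $V$ is \emph{divergence-free} if, for some constant $C_V$ and all such $\chi$,
\begin{equation}\label{divfree}
Q_0V=V,\qquad \sum_x\|Q_xV\|^2<\infty,\qquad\|V(\chi)\|^2\leq C_V\sum_{x\sim y}(\chi(x)-\chi(y))^2 .
\end{equation}
In this section constants may also depend on $V$.

Fix a smooth $\theta\geq0$, supported in $B(0,1)$, whose integer translates sum to $1$, and set $\theta_k:=\theta(\cdot/k)$. Fix also a Lipschitz function $\psi_0:\R^2\to[0,1]$, equal to $1$ on $B(0,\frac12)$ and supported in $B(0,\frac34)$. An \emph{$L$-cutoff} is a $(C_0/L)$-Lipschitz function $\psi:\R^2\to[0,1]$, equal to $1$ on $B(0,L/4)$ and supported in $B(0,L)$. The absolute constant $C_0$ is chosen so that
\begin{equation}\label{psi}
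\psi=\sum_{u\in k\Z^2}\psi_0(u/L)\,\theta_k(\cdot-u)
\end{equation}
is an $L$-cutoff whenever $L\geq4k$. By \eqref{divfree}, $\|V(\psi)\|\leq C$ for all $L$-cutoffs with $L\ge1$. Finally, a vector $F$ is \emph{$(k,L)$-admissible} if
$$\|Q_{B(x,k)}F\|\leq k^2\qquad\text{for all }x\in\Z^2\cap B(0,10L).$$

\begin{thm}\label{liouville}
Let $V$ be divergence-free and let $\varepsilon>0$. There are a power of two $k$, an integer $L\geq k$ and an $L$-cutoff $\psi$ such that
\begin{equation}\label{goal}
|\langle V(\psi),F\rangle|\leq\varepsilon L^2\qquad\text{for all $(k,L)$-admissible }F.
\end{equation}
\end{thm}

To prove it, we split $V$ into two parts, according to whether it is sensitive to resampling far from the origin.

\subsection{Regular and singular vectors}

We call a vector $X$ \emph{regular} if $\|Q_{sA}X\|\to0$ as $s\to\infty$, for every compact $A\subset\R^2\setminus\{0\}$. The regular vectors form a closed subspace. It is invariant under the translations, and under every $P_B$ because $P_B$ commutes with $Q_{sA}$ for large $s$. So the orthogonal projection $\cR$ onto this subspace commutes with all these operators. In particular, $\cR V$ and $(1-\cR)V$ are divergence-free when $V$ is.

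For a line $\ell$ through the origin, let $S(\ell,w,\rho)$ be the set of points of $B(0,\rho)$ at Euclidean distance at least $w$ from $\ell$.

\begin{lemm}\label{directions}
Suppose that $\cR X=0$. Then for all but countably many lines $\ell$, and all $w>0$, we have $P_{S(\ell,w,\rho)}X\to0$ as $\rho\to\infty$.
\end{lemm}

\begin{proof}
As $\rho\to\infty$, the projections $P_{S(\ell,w,\rho)}$ decrease to a projection $E_{\ell,w}$. As $w\to\infty$, these increase to a projection $E_\ell$. By \eqref{markov}, $E_\ell$ commutes with every $P_A$, hence with every $E_{\ell'}$. It also commutes with $\cR$.

Let $\ell\neq\ell'$ and $Y:=E_\ell E_{\ell'}X$. If a bounded set $B$ is at distance at least $w$ from $\ell$, then $\|Q_BY\|\leq\|Y-E_{\ell,w}Y\|$, which tends to $0$ as $w\to\infty$. The same holds for $\ell'$. Given a compact $A\not\ni0$, choose $a>0$ such that each point of $A^{+a}$ is at distance at least $2a$ from one of the two lines. Proposition \ref{twopoinc}(a), at scale $\lfloor as/\kappa\rfloor$, bounds $\|Q_{sA}Y\|^2$ by a fixed multiple of a sum of boundedly many terms $\|Q_BY\|^2$. Each of these balls $B$ is at distance at least $as$ from $\ell$ or from $\ell'$. Hence $Y$ is regular. Since $\cR Y=0$, we get $Y=0$.

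The vectors $E_\ell X$ are therefore pairwise orthogonal. As $\langle X,E_\ell X\rangle=\|E_\ell X\|^2$, Bessel's inequality gives $\sum_\ell\|E_\ell X\|^2\leq\|X\|^2$. So $E_\ell X=0$ for all but countably many $\ell$, and $E_{\ell,w}\leq E_\ell$.
\end{proof}

\subsection{The singular part}

\begin{prop}\label{singular}
Let $V$ be divergence-free with $\cR V=0$, and let $\varepsilon>0$. There is $k_0$ such that \eqref{goal} holds for all integers $k\geq k_0$ and $L\geq k_0k$, and all $L$-cutoffs $\psi$.
\end{prop}

\begin{proof}
By Lemma \ref{directions}, there are two perpendicular lines $\ell_1,\ell_2$ such that
$$\varepsilon_\rho:=\max_i\|P_{S(\ell_i,20,\rho)}V\|\longrightarrow0\qquad(\rho\to\infty).$$
Fix $\eta\in(0,\frac1{20})$ and $\rho\geq30$. Let $k$ be large in terms of $\eta$ and $\rho$, let $L\geq k$, and let $F$ be admissible. Set $H:=\sum_{|x|\leq2L}Q_x$ and $G:=\mathbf 1_{H\leq k^{-2}}F$. Corollary \ref{diffusive} gives $\|F-G\|^2+k^2\langle G,HG\rangle\leq CL^2k^2$. Hence
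\begin{equation}\label{smooth}
\|F-G\|\leq CLk,\qquad\sum_{|x|\leq2L}\|Q_xG\|\leq CL^2 .
\end{equation}

Consider a square grid of mesh $k/2$, with lines parallel to $\ell_1$ and $\ell_2$, shifted uniformly at random. Let $d(\cdot)$ be the Euclidean distance to its lines. Let $D_t$ be the set of points with $d\geq t$ in the squares that meet $B(0,L)$, and let $\Pi_t:=P_{D_t}$. For $t\geq1$, the set $D_t$ is a union of at most $C(L/k)^2$ pieces of diameter at most $k$, at mutual distance more than $1$. So $\|(1-\Pi_t)F\|\leq CLk$, and the same bound holds for $G$.

Choose $t$ uniformly among the multiples of $5$ in $[\eta k,2\eta k]$, independently of the grid. For a given grid the projections $\Pi_t-\Pi_{t-5}$ are mutually orthogonal, so
\begin{equation}\label{mart}
\E\|(\Pi_t-\Pi_{t-5})G\|^2\leq CL^2k/\eta .
\end{equation}
Since $\|V(\psi)\|\leq C$, we have
\begin{equation}\label{split}
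\langle V(\psi),F\rangle=\E\sum_{|x|\leq L}\psi(x)\langle V_x,\Pi_tG\rangle+O(Lk).
\end{equation}
If $d(x)\geq t+3$, then $B(x,1)\subset D_t$ and the term of index $x$ vanishes. If $d(x)\leq t-3$, then $Q_x$ commutes with $\Pi_t$ and the term is at most $C\|Q_xG\|$ in absolute value. This case has probability at most $C\eta$, so by \eqref{smooth} it contributes $O(\eta L^2)$.

It remains to treat $\partial:=\{x\in\Z^2:|x|\leq L,\ |d(x)-t|<3\}$. Call $x\in\partial$ \emph{good} if all grid lines but one are at Euclidean distance at least $t+3\rho$ from $x$. A given point belongs to $\partial$ with probability at most $C/k$. It belongs to $\partial$ without being good with probability at most $C\rho/k^2$. For good $x$, set $E_x:=P_{x+S(\ell_i,20,\rho)}$, where $\ell_i$ is parallel to the nearest grid line. For the other points of $\partial$, set $E_x:=1$.

If $x$ is good, the set $x+S(\ell_i,20,\rho)$ has two parts. The first lies in $D_t$, and $d\geq t+17$ on it. On the second, which we call $S^-$, we have $d\leq t-17$. It follows that $E_x$ commutes with $Q_y$ for all $y\in\partial$, and that $(1-E_x)\Pi_tG=\Pi_tQ_{S^-}G$. By Proposition \ref{twopoinc}(a) at scale $1$ and by \eqref{smooth},
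$$\E\sum_{x\in\partial}\|(1-E_x)\Pi_tG\|\leq\frac Ck\sum_{|x|\leq L}\|Q_{B(x,\rho)}G\|\leq C(\rho)\frac{L^2}k .$$
Up to this error, we may replace $V_x$ by $E_xV_x$ in the terms of \eqref{split} with $x\in\partial$.

Split $\partial$ into $16$ classes modulo $4\Z^2$, and let $\partial'$ be one of them. The projections $Q_y$, $y\in\partial'$, commute. Let $N$ be their sum, and let $N^{-1/2}$ vanish on $\ker N$. For $x\in\partial'$ the vector $E_xV_x$ lies in the range of $Q_x$, so
$$\langle E_xV_x,\Pi_tG\rangle=\langle N^{1/2}E_xV_x,\,Q_xN^{-1/2}\Pi_tG\rangle .$$
On the one hand, $N\Pi_{t-5}=0$, and therefore
$$\sum_{x\in\partial'}\|Q_xN^{-1/2}\Pi_tG\|^2=\|\mathbf 1_{N>0}\Pi_tG\|^2\leq\|(\Pi_t-\Pi_{t-5})G\|^2 .$$
On the other hand, since $E_x$ commutes with each $Q_y$,
$$\|N^{1/2}E_xV_x\|^2=\sum_{y\in\partial'}\|Q_yE_xV_x\|^2\leq\Psi(\|E_xV_x\|),\qquad\Psi(a):=\sum_{y\in\Z^2}\min(a^2,\|Q_yV\|^2).$$
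By \eqref{divfree}, $\Psi$ is bounded and tends to $0$ at $0$. Also $\|E_xV_x\|\leq\varepsilon_\rho$ when $x$ is good. Hence
$$\E\sum_{x\in\partial}\Psi(\|E_xV_x\|)\leq C\frac{L^2}{k}\Big(\Psi(\varepsilon_\rho)+\frac\rho k\Big).$$
Using the Cauchy--Schwarz inequality and \eqref{mart}, and collecting all terms, we obtain
$$\frac{|\langle V(\psi),F\rangle|}{L^2}\leq C\frac kL+C\eta+\frac{C(\rho)}k+C\Big(\frac{\Psi(\varepsilon_\rho)+\rho/k}{\eta}\Big)^{1/2}.$$
We choose $\eta$ small, then $\rho$ large, and finally $k_0$ large.
\end{proof}

\subsection{The regular part}

\begin{prop}\label{regular}
Let $V$ be divergence-free and regular. For all $\varepsilon>0$ and $k_0\geq1$, there are a power of two $k\geq k_0$, an integer $L\geq k_0k$ and an $L$-cutoff $\psi$ for which \eqref{goal} holds.
\end{prop}

We need two lemmas. The first one produces from $V$ an exactly local field at large scales. Let us say that a vector $X$ is \emph{localized} in a compact set $S$ if $P_SX=0$, and $Q_AX=0$ for all bounded $A$ disjoint from $S$. Such a vector is also localized in any larger compact set. For a ball $B$, the vector $Q_BX$ is localized in $S\cup B^{+1}$. Vectors localized in disjoint sets are orthogonal.

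For $s=4,8,16,\dots$, take the direct sum of copies of $\cH$ indexed by the shifts $z\in\{0,\dots,s-1\}^2$, with squared norm $\E_z\|X_z\|^2$, and rescale it by $s$. Let $\cH'$ be the ultraproduct of these local systems. For $\chi\in C_c^\infty(\R^2)$ with support $S$, let $Y_0(\chi)\in\cH'$ be the class of the sequence
$$\big(\Pi_zV(\chi(\cdot/s))\big)_z .$$
Here $\Pi_z=P_D$, where $D$ is a union of cells which includes those meeting $s(S^{+5})$, and $D/s$ stays in a fixed bounded set.

\begin{lemm}\label{blowdown}
The vector $Y_0(\chi)$ is localized in $S^{+4}$ and does not depend on the choice of $D$. The map $Y_0$ is linear, commutes with integer translations, and satisfies $\|Y_0(\chi)\|\leq C\|\nabla\chi\|_{L^2(\R^2)}$.
\end{lemm}

\begin{proof}
Write $W:=V(\chi(\cdot/s))$. The norm bound follows from \eqref{divfree}. For a bounded set $A$, let $A_z$ be the union of $sA$ and of the cells of $D$ within distance $1$ from it. Then $sA\subset A_z\subset s(A^{+1})$. Each cell of $D$ is either contained in $A_z$ or at distance more than $1$ from it, so $P_{A_z}$ commutes with $\Pi_z$.

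For $A=S^{+1}$ we have $P_{A_z}W=0$, whence $P_{S^{+2}}Y_0(\chi)=0$. Now let $A$ be disjoint from $S^{+4}$, and set $X:=Q_{s(A^{+1})}W$. Then
$$\|Q_{sA}\Pi_zW\|\leq\|Q_{A_z}\Pi_zW\|=\|Q_{A_z}\Pi_zX\|\leq\|\Pi_zX\| .$$
The norm of $X$ is bounded uniformly in $s$. Moreover $X$ is the sum of the vectors $U_x:=\chi(x/s)Q_{s(A^{+1})}V_x$, and $Q_xU_x=U_x$. Regularity, applied to the closure of $A^{+1}-S$, gives $\sum\|U_x\|^2=o(s^2)$. Corollary \ref{cells} with $w=\eta s$, for arbitrarily small $\eta>0$, then shows that $\E_z\|\Pi_zX\|^2\to0$. So $Q_AY_0(\chi)=0$.

This applies in particular to the smallest choice of $D$. Hence any additional cells act trivially in the limit. Linearity and covariance follow, since finitely many functions can be treated with a common $D$.
\end{proof}

Next we correct $Y_0$ at the scales $a_j:=4\cdot8^j$, by setting
$$Y_{j+1}(\chi):=Y_j(\chi)-\frac1{441}\sum_{x\in a_j\Z^2}Q_{B(x,a_j)}Y_j(\chi),\qquad\cE_j(\chi):=\sum_{x\in a_j\Z^2}\|Q_{B(x,a_j)}Y_j(\chi)\|^2 .$$
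By induction, $Y_j$ is linear and commutes with the translations by $a_j\Z^2$, and $Y_j(\chi)$ is localized in $(\supp\chi)^{+a_j}$. Indeed, assume this for $j$. Then $Q_{B(x,a_j)}Y_j(\chi)$ vanishes unless $\dist(x,\supp\chi)\leq2a_j$. So it depends only on the restriction of $\chi$ to $B(x,3a_j)$. Cutting $\chi$ off outside $B(x,4a_j)$ shows that it is localized in $B(x,5a_j)$, and this gives the claim for $j+1$. It also shows that each term of the sum is orthogonal to all but $21^2=441$ of them. Therefore $\|Y_{j+1}(\chi)\|^2\leq\|Y_j(\chi)\|^2-\cE_j(\chi)/441$, and
\begin{equation}\label{energy}
\sup_j\|Y_j(\chi)\|^2+\sum_j\cE_j(\chi)\leq C\|\nabla\chi\|_{L^2}^2 .
\end{equation}

\begin{lemm}\label{small}
For every $\varepsilon>0$, there are $j$ and a power of two $k\geq a_j$ such that $\|Y_j(\theta_k)\|\leq\varepsilon$.
\end{lemm}

\begin{proof}
If $\chi$ is constant on $B(0,3a_j)$, then $Q_{B(0,a_j)}Y_j(\chi)=0$. Indeed, in dimension two a constant can be extended to a compactly supported function with arbitrarily small Dirichlet norm, and we may use \eqref{energy}. For $v\in\R^2$, let $d_j(v):=Q_{B(0,a_j)}Y_j(\chi)$, where $\chi(y)=v\cdot y$ on $B(0,3a_j)$. This defines a linear map $d_j:\R^2\to\cH'$. Set $\gamma_j:=\|d_j\|/a_j$.

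Let $k\geq a_j$ and $x\in a_j\Z^2$. Subtract from $\theta_k$ its affine Taylor approximation at $x$, and cut the difference off between $B(x,3a_j)$ and $B(x,4a_j)$. The resulting function has Dirichlet norm at most $Ca_j^2/k^2$. Hence, by \eqref{energy},
$$\big\|Q_{B(x,a_j)}Y_j(\theta_k)-\tau_xd_j(\nabla\theta_k(x))\big\|\leq Ca_j^2/k^2 .$$
Both vectors vanish for all but $C(k/a_j)^2$ points $x$, so
\begin{equation}\label{taylor}
\Big|\cE_j(\theta_k)^{1/2}-\Big(\sum_{x\in a_j\Z^2}\|d_j(\nabla\theta_k(x))\|^2\Big)^{1/2}\Big|\leq C\frac{a_j}k .
\end{equation}
Letting $k\to\infty$, we get $\cE_j(\theta_k)\to a_j^{-2}\int\|d_j(\nabla\theta)\|^2$. This limit is at least $c\gamma_j^2$, because the matrix $\int\nabla\theta\otimes\nabla\theta$ is positive definite. Since $\|\nabla\theta_k\|_{L^2}$ does not depend on $k$, Fatou's lemma and \eqref{energy} give $\sum_j\gamma_j^2<\infty$.

Now take $k=Ma_j$, with $M\geq\kappa$ a power of two. By \eqref{taylor}, $\cE_j(\theta_k)\leq C(\gamma_j^2+M^{-2})$. The vector $Y_j(\theta_k)$ is localized in $B(0,2k)$. A partition of unity writes it as a finite sum of vectors localized in balls of radius $2a_j$. So Proposition \ref{twopoinc}(b) applies at scale $a_j$, and gives
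$$\|Y_j(\theta_k)\|^2\leq CM^{2-\alpha}\gamma_j^2+CM^{-\alpha}.$$
We choose $M$ large, and then $j$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{regular}]
Take $j$ and $k$ from Lemma \ref{small}. Let $L\geq k_0k$ be a large integer and let $\psi$ be given by \eqref{psi}. Suppose that $F'\in\cH'$ satisfies $\|Q_{B(x,k)}F'\|\leq k^2$ for all $x\in\Z^2\cap B(0,4L)$. By Proposition \ref{twopoinc}(a), $\|Q_{B(u,2k)}F'\|\leq Ck^2$ for $|u|\leq L$. The vector $Y_j(\psi)$ is a sum of at most $C(L/k)^2$ vectors of norm at most $\varepsilon$, each localized in such a ball $B(u,2k)$. Hence $|\langle Y_j(\psi),F'\rangle|\leq C\varepsilon L^2$. Moreover, by \eqref{energy},
$$|\langle Y_0(\psi)-Y_j(\psi),F'\rangle|\leq C\sum_{i<j}\cE_i(\psi)^{1/2}\,\frac L{a_i}\,k^2\leq CLk^2 .$$

For each $s=4,8,\dots$, let $F_s\in\cH$ be any $(sk,sL)$-admissible vector, and set $F'_s:=s^{-2}Q_{B(0,5sL)}F_s$. This sequence is bounded, by Proposition \ref{twopoinc}(a) at scale $sk$. Viewed as constant in $z$, it defines a vector $F'\in\cH'$ as above. In the definition of $Y_0(\psi)$ we may use at most $CL^2$ cells, and then $\|(1-\Pi_z)F_s'\|\leq CLk^2$. Since $\|V(\psi(\cdot/s))\|\le C$, we get along the ultrafilter
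$$\lim_s\frac{|\langle V(\psi(\cdot/s)),F_s\rangle|}{(sL)^2}=\lim_s\frac{|\langle V(\psi(\cdot/s)),F'_s\rangle|}{L^2}\leq\frac{|\langle Y_0(\psi),F'\rangle|}{L^2}+C\frac{k^2}L\leq C\varepsilon+C\frac{k^2}L .$$
Take $L\geq k^2/\varepsilon$. As the vectors $F_s$ were arbitrary, there are arbitrarily large $s$ for which the triple $(sk,sL,\psi(\cdot/s))$ satisfies \eqref{goal} with $3C\varepsilon$ in place of $\varepsilon$. The constant $C$ does not depend on $\varepsilon$, so the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
Apply Proposition \ref{singular} to $(1-\cR)V$ and $\varepsilon/2$. With the resulting $k_0$, apply Proposition \ref{regular} to $\cR V$ and $\varepsilon/2$, and add the two bounds.
\end{proof}

\section{Growth of the Poincar\'e constant}\label{secgrowth}

We return to the torus. We call $r\geq m$ \emph{dyadic} if $n/r$ is a power of two. For such $r$, set
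$$H_r:=\sum_{u\in r\Z^2/n\Z^2}Q_{B(u,r)},$$
and let $t_r$ be the best constant in $\Var_\mu(f)\leq t_r\langle f,H_rf\rangle$. If $t_r$ is finite, then so is $t_{r'}$ for all dyadic $r'\ge r$.

\begin{prop}\label{step}
There is a power of two $K=K(m)\geq4$ with the following property. If $\mu$ satisfies Assumptions \ref{loc}--\ref{erase}, if $r\leq n/K^2$ is dyadic, and if $K^3\leq t_r<\infty$, then $t_{Kr}\leq t_r/(2K^2)$.
\end{prop}

\begin{proof}
Suppose that for each $K=4,8,\dots$ there is a counterexample $(n,\mu,r)$, with the same $m$. Let $h$ be a centered unit eigenfunction of $H_{Kr}$ with eigenvalue $1/t_{Kr}$. For a power of two $k$, set $e_k:=\langle h,H_{kr}^{-1}h\rangle$, where inverses are taken on centered functions.

For $k\leq K/4$, Corollary \ref{diffusive} gives $\min(1,(K/k)^2H_{kr})\leq CH_{Kr}$. Taking inverses, we get
$$\frac K2\leq\frac{t_r}{2K^2}<t_{Kr}=e_K\leq C\Big(1+\frac{k^2}{K^2}e_k\Big).$$
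For large $K$, it follows that $k^2e_k\geq ct_r\geq ce_1$. In particular $e_1\to\infty$. Set
$$g:=e_1^{-1/2}H_r^{-1}h,\qquad f_k:=e_1^{1/2}e_{2k}^{-1}H_{2kr}^{-1}h .$$
The function $g$ maximizes $\langle h,\cdot\rangle$ among functions of unit energy. Its Euler--Lagrange equation makes it almost harmonic:
\begin{equation}\label{EL}
\langle g,H_rg\rangle=1,\qquad\|H_rg\|^2=1/e_1\longrightarrow0 .
\end{equation}
For fixed $k$ and large $K$ we also have
\begin{equation}\label{test}
\langle f_k,H_rg\rangle=1,\qquad\langle f_k,H_{2kr}f_k\rangle=e_1/e_{2k}\leq Ck^2 .
\end{equation}

Let $\cH_K$ be the space of maps $X:r\Z^2/n\Z^2\to L^2(\mu)$, with $\|X\|^2=\sum_u\|X(u)\|^2$. Define
$$(P_AX)(u):=P_{u+rA}X(u),\qquad(\tau_xX)(u):=X(u+rx).$$
Since $n/r\to\infty$, Proposition \ref{twopoinc} shows that the ultraproduct $\cH$ of these spaces is a local system. Identify a function with the corresponding constant map, and set $V:=Q_0g$. Then $V_x=Q_xg$ and $\|V\|=1$.

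Let us check that the class of $V$ in $\cH$ is divergence-free. Lemma \ref{knabe}, applied to the translates of $\chi$, gives
$$\|V(\chi)\|^2\leq\|H_rg\|^2\sum_x\chi(x)^2+C\sum_{x\sim y}(\chi(x)-\chi(y))^2 .$$
Summing over $x$ in the discrete torus, we also have $\sum_x\langle V_0,V_x\rangle=\|H_rg\|^2$. For $|x|>3$ the term of index $x$ equals $\|Q_xV\|^2$. Hence $\sum_{|x|>3}\|Q_xV\|^2\leq\|H_rg\|^2+49$. By \eqref{EL}, the limit satisfies \eqref{divfree}.

Let $\varepsilon>0$, and let $k,L,\psi$ be given by Theorem \ref{liouville}. Each ball $B(u,kr)$ lies in a block of $H_{2kr}$, and each such block contains at most $Ck^2$ of these balls. So \eqref{test} gives $\|Q_{B(x,k)}f_k\|\leq Ck^2$ in $\cH_K$, for all $x\in\Z^2$. By Proposition \ref{twopoinc}(a), the vectors $F:=Q_{B(0,20L)}f_k$ are bounded uniformly in $K$. Their class in $\cH$, divided by a constant $C=C(m)$, is $(k,L)$-admissible. But for $|x|\leq L$ we have $\langle V_x,F\rangle=\langle H_rg,f_k\rangle=1$. Hence
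$$cL^2\leq\sum_x\psi(x)=\langle V(\psi),F\rangle\leq C\varepsilon L^2 ,$$
which is false for small $\varepsilon$.
\end{proof}

We shall also use the detectability lemma \cite[Corollary 3]{AAV}. Let $H$ be a finite sum of orthogonal projections $Q_i$ on a finite-dimensional space, each commuting with all but $b$ others, and let $\gamma$ be its spectral gap. Then the product of the $1-Q_i$, in any order, has norm at most $(1+\gamma/b^2)^{-1/2}$ on $(\ker H)^\perp$.

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $n\geq m$ and $C_P(\mu)<\infty$. Let $r_0\in[m,2m)$ be dyadic. Comparing blocks gives $t_{r_0}\leq C\,C_P(\mu)$. Set $r_i:=K^ir_0$ and $\delta:=1/\log_2K$, so that $2K^2=K^{2+\delta}$. Let $i$ be the first index for which $r_i>n/K^2$ or $t_{r_i}<K^3$. If $i\geq1$, Proposition \ref{step} gives $K^3\leq t_{r_{i-1}}\leq K^{-(2+\delta)(i-1)}t_{r_0}$. So in all cases
$$r:=r_i\leq C(1+C_P(\mu))^{1/(2+\delta)}.$$

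If $r>n/K^2$, then $d\leq Cr$, and the claim follows from the Cauchy--Schwarz inequality. Otherwise $H_r$ has spectral gap at least $K^{-3}$. Group its blocks into $16$ layers according to their centers modulo $4r\Z^2$, and let $\Gamma$ be the product of the $P_{B(u,r)}$, layer by layer. By the detectability lemma, $\Gamma$ has norm at most $1-c$ on centered functions.

When a layer is applied to a function of the spins in a set $S$, only the blocks meeting $S$ act, and the result depends on the spins in $S^{+3r}$. So for $48jr<d$, the function $\Gamma^jg$ is obtained from $g$ by applying projections which all fix $f$. Therefore
$$|\Cov_\mu(f,g)|=|\Cov_\mu(f,\Gamma^jg)|\leq(1-c)^j\sqrt{\Var_\mu(f)\Var_\mu(g)},$$
and we take $j$ as large as possible.
\end{proof}

\subsection{Application: the Potts models}\label{secpotts}

Let $q\in\{2,3,4\}$. We allow couplings $\beta_e\in[0,\beta_c]$ depending on the edge $e$ of $(\Z/n\Z)^2$, and set $p_e:=1-e^{-\beta_e}$. Place a variable $\omega_e\in\{0,1\}$, closed or open, at the midpoint of each edge. The Edwards--Sokal measure
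$$\mu(\sigma,\omega)\propto\prod_{e=xy}\big((1-p_e)\mathbf 1_{\omega_e=0}+p_e\mathbf 1_{\omega_e=1}\mathbf 1_{\sigma_x=\sigma_y}\big)$$
is a Markov field. Its marginals are the Potts measure $\pi$ and the random-cluster measure. We use the FKG inequality for the latter, and its monotonicity in the $p_e$ and in the boundary condition (see \cite{Gri}).

We also need the crossing estimates of Duminil-Copin, Sidoravicius and Tassion \cite[Theorems 3 and 4, and the remark on \textbf{P5}]{DST}. For $1\le q\le 4$ and $a,\epsilon>0$, there is $c>0$ such that for all $N\ge1$, under the critical random-cluster measure on $[-\epsilon N,(a+\epsilon)N]\times[-\epsilon N,(1+\epsilon)N]$ with any boundary condition, $[0,aN]\times[0,N]$ is crossed horizontally with probability at least $c$. By self-duality the same holds for dual crossings. Gluing crossings with the FKG inequality gives the following standard consequences at criticality.
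\begin{enumerate}
\item[(R1)] Let $u$ be larger than a suitable constant, and let $S$ be an axis-parallel rectangle with sides at most $20u$. Under the wired measure on $S^{+u/2}$, with probability at least $c$ no open path joins $S^{+1}$ to the boundary.
\item[(R2)] Under the free measure on a box of side $n$, two vertices at distance at least $n/4$ from the boundary are connected with probability at least $n^{-C}$.
\end{enumerate}

Let $S$ and $u$ be as in (R1), and let $I$ be a set of vertices. Let $W$ be the set of vertices in $S^{+u}\setminus I$. We call \emph{active} the spins of $W$, and the edges with an endpoint in $W$ and none in $I$. The next lemma rests on a classical exploration coupling, used for the Potts model in \cite{Ale,GL}.

\begin{lemm}\label{minor}
There is a probability measure $\nu_{S,I}$ on the active variables located in $S$ with the following property. Condition $\mu$ on any values of the inactive variables for which all edges between $I$ and its complement are closed. Then the law of the active variables in $S$ is at least $c\,\nu_{S,I}$. If $I=\emptyset$ and $S=B(z,6u)$, one can require that $\nu_{S,I}$-almost surely no open path joins $B(z,4u)$ to the complement of $B(z,5u)$.
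\end{lemm}

\begin{proof}
Let $\phi$ be the random-cluster measure on the active edges, with the vertices outside $W$ wired together. The conditional law of the active edges is $\phi$ conditioned on a decreasing event, namely that no two vertices outside $W$ with different spins are connected.

Sample a configuration with law $\phi$, and a smaller one with the conditioned law, one edge at a time. This is possible by the FKG inequality and monotonicity in the boundary condition. At each step, choose an edge adjacent to the cluster of the wired vertices in the revealed part of the larger configuration, and stop when there is none. Let $W_0\subset W$ be the set of vertices not reached. Its law depends only on $\phi$. All edges leaving $W_0$ are closed in both configurations. So, given the revealed edges, the variables inside $W_0$ follow the Edwards--Sokal measure on $W_0$ with free boundary condition, whatever the conditioning was.

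By (R1) and monotonicity, $W_0$ contains all vertices of $S^{+1}\setminus I$ with probability at least $c$. Averaging the free measures over this event defines $\nu_{S,I}$. In the last case of the statement, each of these free measures gives probability at least $c$ to the required event, again by (R1), and we condition $\nu_{S,I}$ on it.
\end{proof}

We call \emph{forced update} the following random map. It draws the active variables in $S$ from $\nu_{S,I}$, using only $I$ and fresh randomness. It then draws the other active variables from their conditional law. By Lemma \ref{minor}, its transition kernel is at most $1/c$ times the kernel which resamples all active variables.

\begin{prop}\label{check}
The Edwards--Sokal measure satisfies Assumptions \ref{loc}--\ref{erase}, with $m$ depending only on $q$.
\end{prop}

\begin{proof}
Let $u:=s/100$, and consider near $A$ a square grid of mesh $20u$. Keep the closed faces meeting $A$, together with their sides and corners. We proceed in three stages.

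For each corner $z$, perform the forced update with $S=B(z,6u)$ and $I=\emptyset$. Let $I_z$ be the set of vertices connected to $B(z,4u)$ in the current configuration. After this stage, $I_z\subset B(z,5u)$.

For each side $[z,z']$, let $S$ be the rectangle $z+[4u,16u]\times[-u,u]$, or its vertical analogue. If $I_z\subset B(z,5u)$ and $I_{z'}\subset B(z',5u)$, perform the forced update with $I=I_z\cup I_{z'}$. Otherwise do nothing. The event that $I_z$ and $I_{z'}$ take given values depends only on the edges touching $I$, which are inactive. Hence the corresponding resampling kernel preserves $\mu$. The regions modified for different sides are disjoint. No map of this stage changes a set $I_z$ produced in the first stage, its spins, or the edges touching it.

Every variable in $B(z,4u)$ belongs to or touches $I_z$. Every inactive variable in one of the rectangles $S$ belongs to or touches the corresponding set $I$. All these variables were drawn in the first stage. So, after the second stage, the variables in the balls $B(z,4u)$ and in the rectangles $S$ do not depend on the initial configuration. These sets cover the $u$-neighbourhood of the boundary of each face.

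Finally, for each face, resample the variables in the open square $z+(u,19u)^2$ from their conditional law, $z$ being the lower left corner. This uses only variables which have already been erased, so Assumption \ref{erase} holds.

Each map reads and modifies only the variables within distance $8u$ from its corner, side or face. This gives Assumption \ref{loc}. The order inside each stage is arbitrary, so each stage can be arranged in boundedly many layers, which gives Assumption \ref{depth}. Each kernel is at most $1/c$ times a kernel preserving $\mu$, which gives Assumption \ref{dens}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{potts}]
Let us first show that $C_P(\mu)\leq2+\trel$. Given $\sigma$, the edges are independent. So the Efron--Stein inequality gives
$$\E\Var(f\,|\,\sigma)\leq\sum_e\|Q_{\{e\}}f\|^2\leq2\sum_x\|Q_{B(x,1)}f\|^2 .$$
Next, $\E[P_{B(x,1)}f\,|\,\sigma]$ does not depend on $\sigma_x$, and its $L^2$ distance to $\E[f\,|\,\sigma]$ is at most $\|Q_{B(x,1)}f\|$. Hence $\Var(\E[f\,|\,\sigma])\leq\trel\sum_x\|Q_{B(x,1)}f\|^2$. Adding the two bounds proves the claim. Note also that $\trel\geq1$, as one sees with a function of a single spin.

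The correlation coefficient of $\mathbf 1_{\sigma_x=1}$ and $\mathbf 1_{\sigma_y=1}$ is the probability $\mu(x\leftrightarrow y)$ that $x$ and $y$ are connected. So Theorem \ref{main} and Proposition \ref{check} give
\begin{equation}\label{connect}
\mu(x\leftrightarrow y)\leq C\exp\big(-c\,|x-y|\,\trel^{-1/(2+\delta)}\big).
\end{equation}
This also covers the free box. Indeed, we can embed it in a torus of side $2n$ and give coupling $0$ to the other edges, which does not change $\trel$.

At $\beta_c$, by (R2) and monotonicity, there are $x,y$ with $|x-y|\geq cn$ and $\mu(x\leftrightarrow y)\geq n^{-C}$. So \eqref{connect} yields $\trel\geq c(n/\log n)^{2+\delta}$.

For $\beta<\beta_c$, let $\phi^0$ be the free random-cluster measure on $\Z^2$. By definition, $1/\xi(\beta)$ is the exponential decay rate of $\phi^0(0\leftrightarrow(j,0))$ as $j\to\infty$. By monotonicity, $\liminf_n\mu(0\leftrightarrow y)\geq\phi^0(0\leftrightarrow y)$. Letting $n\to\infty$ and then $j\to\infty$ in \eqref{connect} gives $\liminf_n\trel\geq c\,\xi(\beta)^{2+\delta}$. Both statements now follow with $\delta/2$ in place of $\delta$.
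\end{proof}

\section{Comparison}

The bound \eqref{known} holds for every Markov field in every dimension, with explicit constants. Theorem \ref{main} has a better exponent, but it cannot hold without some assumption. Indeed, consider independent Ising chains on the rows of the torus, with weights $e^{\beta\sigma_x\sigma_y}$ and $n$ large. As $\beta\to\infty$, their correlation length is of order $e^{2\beta}$, and their relaxation time is $(1-\tanh2\beta)^{-1}$, of order $e^{4\beta}$ \cite{Gla}. So \eqref{known} is sharp for this family.

Our exponent $\delta$ comes from a compactness argument and is not explicit. Theorem \ref{potts} shows that
$$\liminf_{n\to\infty}\frac{\log\trel}{\log n}>2$$
for the critical three-state and four-state Potts models. It does not prove that the limit exists, nor does it give its value.

\end{document}
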